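\documentclass[10pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\grp}[1]{\langle{#1}\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Can}{\mathfrak{C}}
\newcommand{\Grig}{\mathfrak{G}}
\newcommand{\Con}{\mathcal{C}(\Sigma)}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\QED}{\hfill$\Box$\medskip}

\title[Uniform growth and commensurability]{Uniform exponential growth is not a commensurability~invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a finitely presented group in which every generating set contains a free basis of a rank-two free group, and which has an index-four subgroup of non-uniform exponential growth. Thus uniform exponential growth does not pass to finite-index subgroups and is not a quasi-isometry invariant. Uniform bounds on the return probability of simple random walks fail to pass to finite-index subgroups as well. The construction begins with a finitely presented, acylindrically hyperbolic group of non-uniform exponential growth, built from Thompson's group $V$.
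\end{abstract}

\maketitle

\section{Introduction}

\noindent For a group $G$ with a finite generating set $A$, write $b(G,A,n)$ for the size of the ball of radius $n$ in the word metric. This function is submultiplicative, so one may define
\[ h(G,A)=\lim_{n\to\infty}\frac{\log b(G,A,n)}{n}=\inf_{n\geq 1}\frac{\log b(G,A,n)}{n},
\qquad h(G)=\inf_A h(G,A). \]
Exponential growth means that $h(G,A)>0$, a condition independent of $A$. It is called \emph{uniform} when $h(G)>0$ and \emph{non-uniform} when $h(G)=0$.

Exponential growth is a quasi-isometry invariant. For uniform exponential growth, half of the corresponding statement about finite-index subgroups is known: Shalen and Wagreich \cite{SW} showed that
\[ h(H)\leq (2[G:H]-1)\,h(G) \]
for any finite-index subgroup $H<G$. So uniformity passes from $H$ up to $G$. This is the first step in Mangahas's proof that every finitely generated, not virtually abelian subgroup of a mapping class group has short free generators in every word metric, and hence uniform exponential growth \cite{Ma}. She also points out that the index really matters: the groups of Grigorchuk and de la Harpe \cite{GH} embed in mapping class groups and grow arbitrarily slowly, although they have fast-growing subgroups of finite index.

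Does uniformity also pass down from $G$ to $H$? More generally, is it a quasi-isometry invariant? To our knowledge both questions have remained open; see \cite{dlH} for background. Among linear groups in characteristic zero \cite{EMO}, hyperbolic groups \cite{Ko}, and subgroups of mapping class groups, exponential growth is always uniform, so no counterexample can be found there. Groups of non-uniform exponential growth have been known since Wilson \cite{W}, and Sauer and Schesler recently found the first finitely presented one, Thompson's group $V$ \cite{SS}. We answer both questions negatively, with finitely presented groups.

\begin{thm}\label{mainthm} For every $r\geq 2$ there is a finitely presented group $G$ with a normal subgroup $H$ of index $2^r$, such that the following hold.
\begin{itemize}
\item \emph{(Free bases)} Every generating set of $G$ contains $r$ elements which freely generate a free group of rank $r$. In particular $h(G)\geq\log(2r-1)$.
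\item \emph{(Slow subgroup)} The group $H$ has exponential growth, and $h(H)=0$.
\end{itemize}
\end{thm}

The first item is the conclusion of Mangahas's theorem in its strongest form, with the free generators of word length one. Even this gives no control over a subgroup of index four.

\begin{cor}\label{qi} Some finitely presented group of uniform exponential growth has an index-two subgroup of non-uniform exponential growth. Hence uniform exponential growth is invariant neither under commensurability nor under quasi-isometry.
\end{cor}

We obtain $H$ as a quotient of a group $K$ which is of some interest on its own. Sauer and Schesler produced an acylindrically hyperbolic group of non-uniform exponential growth, as a common quotient of infinitely many groups $\mathrm{Aut}(F_n)$ \cite{SS}. That construction imposes infinitely many relations. The group $K$ is explicit and needs only finitely many.

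\begin{thm}\label{slow} There is a finitely presented, acylindrically hyperbolic group $K$ with symmetric generating sets $A_n$ of bounded size such that $h(K,A_n)\to 0$.
\end{thm}

Short free generators also control random walks \cite{Ma}. For a finite symmetric generating set $A$ of $G$, let $p^{(n)}$ be the probability that the simple random walk is back at the identity after $n$ steps, and let $\lambda(G,A)=\lim_n (p^{(2n)})^{1/2n}$ be the spectral radius.

\begin{cor}\label{rwalk} Let $G$ and $H$ be the groups constructed for Theorem \ref{mainthm}. Every symmetric generating set $A$ of $G$ with $|A|=k$ satisfies $\lambda(G,A)\leq 1-(4-2\sqrt3)/k$. On the other hand, $H$ has symmetric generating sets of bounded size whose spectral radii tend to $1$.
\end{cor}

The idea of the proof is to make $G$ act on a hyperbolic space so that every element outside $H$ moves every point very far. This leaves room for slow generating sets of $H$, but no generating set of $G$ can stay inside $H$. There are three steps.
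\begin{itemize}
\item[(a)] We extend a right-angled Coxeter group by $V$ to get $K$, and find slow generating sets for it.
\item[(b)] We add small cancellation relators to a free product $K*F_r$, which turn the image $H$ of $K$ into a normal subgroup of finite index. The relators overlap in pieces of length $O(\log M)$, while the quotient by $H$ has elements of length $M$.
\item[(c)] We show that elements lying over those long elements have large displacement, and apply Nielsen reduction.
\end{itemize}

The generating sets in (a) follow the method of Sauer and Schesler, which rests on work of Bartholdi and Erschler \cite{BE}. Relators that force a subgroup to be normal, or to fill up a quotient, go back to Rips \cite{R} and Olshanskii \cite{Ol}; we use the geometric small cancellation theory of Delzant and Gromov \cite{DG}, in Coulon's formulation. Nielsen reduction in hyperbolic spaces was proposed by Gromov and carried out by Arzhantseva \cite{A} and by Kapovich and Weidmann \cite{KW}. What is new here is the group $K$ and the separation of scales in (b).

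\section{Preliminaries}

\subsection{Two groups acting on the Cantor set.}

Let $\Can$ be the space of infinite binary sequences. A \emph{cylinder} is the set of sequences with a given finite prefix. Call a homeomorphism between nonempty clopen subsets of $\Can$ a \emph{chart} if its domain can be partitioned into finitely many cylinders, on each of which it replaces the prefix by another one. Each nonempty clopen set is a disjoint union of $k$ cylinders for all large $k$, so there is a chart between any two of them.

Thompson's group $V$ consists of the charts $\Can\to\Can$. It is finitely presented and simple \cite{CFP}. For a nonempty clopen set $U$, the subgroup $V(U)$ of elements fixing $\Can-U$ pointwise is isomorphic to $V$.

Grigorchuk's group $\Grig$ is generated by four involutions $a,b,c,d$ of $\Can$. The first changes the first digit, and the others are given by
\[ \begin{array}{lll}
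b(0\xi)=0a(\xi),\quad & c(0\xi)=0a(\xi),\quad & d(0\xi)=0\xi,\\
b(1\xi)=1c(\xi), & c(1\xi)=1d(\xi), & d(1\xi)=1b(\xi).
\end{array} \]
Each generator changes at most one digit of any sequence. The group also acts on the set $L_n=\{0,1\}^n$ of prefixes of length $n$, and this action is transitive. For a word $w=g_1\cdots g_l$ in $a,b,c,d$, put
\[ O(w)=\{g_1\cdots g_i(111\cdots) : 0\leq i\leq l\}. \]
In the terminology of \cite{BE}, where actions are on the right, this is the inverted orbit of the reversed word.

\begin{thm}[Grigorchuk \cite{Gr}, Bartholdi--Erschler \cite{BE}]\label{be} There are $C>0$ and $0<\alpha<1$ with the following property for all $l\geq1$. The words $w$ of length at most $l$ represent at most $\exp(Cl^\alpha)$ elements of $\Grig$, they give at most $\exp(Cl^\alpha)$ different sets $O(w)$, and each of these sets has at most $Cl^\alpha$ points.
\end{thm}

\noindent The statements about $O(w)$ are Proposition 4.4 and Lemma 4.9 of \cite{BE}.

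\subsection{Lines in cube complexes.}

Let $\Sigma$ be a CAT(0) cube complex, possibly of infinite dimension. We use only its vertices, edges and hyperplanes \cite{Sa}. A hyperplane $J$ divides the vertices into two half-spaces, and two hyperplanes \emph{cross} if all four intersections of their half-spaces are nonempty. Say two hyperplanes \emph{meet} if they cross or coincide. The \emph{carrier} of $J$ is the set of endpoints of edges dual to $J$. A hyperplane separating two vertices of the carrier of $J$ meets $J$. Distinct edges at a vertex are dual to distinct hyperplanes.

The \emph{contact graph} $\Con$ has a vertex for each hyperplane, and an edge of length one whenever two carriers intersect.

\begin{thm}[Hagen \cite{Ha}]\label{hagen} The contact graph of any CAT(0) cube complex is quasi-isometric to a tree. In particular it is hyperbolic.
\end{thm}

Consider a bi-infinite edge path $\ell$ with edges $e_j$, dual to hyperplanes $J_j$, for $j\in\Z$. Call $\ell$ a \emph{taut line} if for every $j$ the edges $e_j$ and $e_{j+1}$ are distinct, $J_j$ does not cross $J_{j+1}$, and no hyperplane crosses both. The next lemma says that taut lines which are close in $\Con$ actually overlap in $\Sigma$.

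\begin{lmm}[Overlap of taut lines]\label{overlap} Let $\ell$ be a taut line, with notation as above.
\begin{itemize}
\item[(i)] The sequence $(J_j)$ is a geodesic in $\Con$.
\item[(ii)] Let $\kappa\geq0$ be an integer and $k-i\geq2\kappa+3$. Suppose each of $J_i$ and $J_k$ is within distance $\kappa$ of a hyperplane dual to an edge of another taut line $\ell'$. Then $\ell'$ contains $e_j$ whenever $i+\kappa<j<k-\kappa$.
\end{itemize}
\end{lmm}

\noindent \textbf{Proof.} Let $x_j$ be the vertex between $e_j$ and $e_{j+1}$, let $J_j^+$ be the half-space of $J_j$ containing $x_j$, and let $J_j^-$ be the other one. The vertices $x_{j-1},x_j,x_{j+1}$ lie in three of the four intersections of half-spaces of $J_j$ and $J_{j+1}$. The fourth is therefore empty, that is, $J_{j+1}^+\subset J_j^+$. By this nesting, a hyperplane crossing two of the $J_j$ would cross two consecutive ones. Hence \emph{each hyperplane meets at most one $J_j$}.

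Take a path of length at most $\kappa$ in $\Con$ starting at $J_i$. It has at most $\kappa$ further vertices, so for some $m$ with $i<m\leq i+\kappa+1$ none of its vertices meets $J_m$. Then each of their carriers lies on one side of $J_m$. Consecutive carriers intersect, so all of them lie in $J_m^-$. The same argument applies in the other direction, and we conclude:
\begin{itemize}
\item[$(*)$] A hyperplane within distance $\kappa$ of $J_i$ has its carrier in $J_j^-$ for $j>i+\kappa$, and in $J_j^+$ for $j<i-\kappa$.
\end{itemize}
In particular $J_j$ is not within distance $\kappa$ of $J_i$ if $|i-j|>\kappa$. As consecutive $J_j$ are adjacent, this proves (i).

For (ii), $(*)$ shows that $\ell'$ has edges on both sides of $J_j$ for each $j$ in the stated range. So each such $J_j$ is dual to an edge of $\ell'$. Suppose $j$ and $j+1$ are both in the range. Their edges on $\ell'$ are consecutive: by $(*)$ applied to $\ell'$ with $\kappa=0$, the hyperplane of an edge in between would separate the carriers of $J_j$ and $J_{j+1}$, which share $x_j$. Let $x'$ be the common vertex of these two edges. Both $x'$ and $x_j$ lie in both carriers, so a hyperplane separating them would meet $J_j$ and $J_{j+1}$. There is none, so $x'=x_j$ and the two edges are $e_j$ and $e_{j+1}$. \QED

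\subsection{Small cancellation and Nielsen moves.}

Hyperbolicity constants refer to the four-point condition. Let a group $P$ act by isometries on a $\delta$-hyperbolic geodesic space $X$; the action need not be proper. Let $\Q$ be a $P$-invariant family of pairs $(N_Y,Y)$, where $Y$ is a bi-infinite geodesic and $N_Y<P$ is an infinite cyclic group translating along $Y$. Two numbers measure the length of pieces and of relators:
\begin{itemize}
\item $\Delta(\Q)$ is the supremum, over distinct members of $\Q$, of the diameter of the intersection of the $5\delta$-neighborhoods of their geodesics;
\item $T(\Q)$ is the infimum of the translation lengths of nontrivial elements of the groups $N_Y$.
\end{itemize}
For $\rho>0$, the \emph{cone-off} $\dot X_\rho$ is the length space obtained by attaching a hyperbolic cone of radius $\rho$ along each $Y$. Let $N$ be the normal subgroup of $P$ generated by all the $N_Y$.

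\begin{thm}[Small cancellation]\label{sc} There is a universal constant $\delta_1>0$ with the following property. For every sufficiently large $\rho$ there are $\delta_0,\Delta_0,T_0>0$, independent of $X$, $P$ and $\Q$, such that if $\delta\leq\delta_0$, $\Delta(\Q)\leq\Delta_0$ and $T(\Q)\geq T_0$, then $\dot X_\rho/N$ is a $\delta_1$-hyperbolic length space.
\end{thm}

\noindent This is the small cancellation theorem of \cite[Section 6]{C1}; see also \cite{C2}, where it is applied to non-proper actions. There $Y$ may be any strongly quasi-convex set. Geodesics qualify once $\delta$ is replaced by a fixed multiple, and we always take $\delta$ that large.

We need just one fact about the cones \cite{C1}. Two points of $Y$ at distance $t$ in $X$ are at distance $\mu(t)$ in the cone over $Y$, where $\mu$ is a nondecreasing concave function with $0\leq\mu(t)\leq t$ and $\mu(t)=2\rho$ for $t\geq\pi\sinh\rho$.

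\begin{lmm}[Displacement in the cone-off]\label{cone} Suppose $\gamma\in P$ fixes no member of $\Q$ and moves every point of $X$ by at least $\pi\sinh\rho$. Then $\gamma$ moves every point of $\dot X_\rho$ by at least $\rho$.
\end{lmm}

\noindent \textbf{Proof.} Since $\mu$ is subadditive, points of $X$ at distance $t$ are at distance at least $\mu(t)$ in $\dot X_\rho$. So $\gamma$ moves points of $X$ by at least $2\rho$ in the cone-off. Now let $x$ lie in a cone, at distance $e$ from $X$. The triangle inequality shows that $x$ moves by at least $2\rho-2e$. It also moves by at least $2e$, because $\gamma x$ lies in a different cone. \QED

Finally, here is our source of free subgroups.

\begin{thm}[Kapovich--Weidmann \cite{KW}]\label{kw} For each $r$ there is a constant $C(r)$ such that the following holds. Let $g_1,\dots,g_r$ be elements of a group acting by isometries on a $\delta$-hyperbolic length space, with $\delta>0$. Either they freely generate a free group of rank $r$, or $(g_1,\dots,g_r)$ is Nielsen equivalent to a tuple whose first entry moves some point by less than $C(r)\delta$.
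\end{thm}

\noindent This is Theorem 1.1 of \cite{KW}, which is stated for geodesic spaces. For a length space, apply it to the graph joining any two points at distance at most $\delta$ by an edge of length $\delta$. This changes distances by at most $\delta$, and so only affects the value of $C(r)$.

\section{Long cosets, free bases}\label{fast}

\noindent We first define $K$. Let $\I$ be the set of charts $\varphi:\Can\to U_\varphi$ whose image $U_\varphi$ is a \emph{proper} subset of $\Can$. Form the right-angled Coxeter group
\[ W=\grp{\,s_\varphi\ (\varphi\in\I)\mid s_\varphi^2=1,\ [s_\varphi,s_\psi]=1\text{ if }U_\varphi\cap U_\psi=\emptyset\,}. \]
The group $V$ acts on $\I$ by composition, and we set
\[ K=W\rtimes V,\qquad v s_\varphi v^{-1}=s_{v\varphi}. \]

\begin{lmm}\label{fp} The group $K$ is generated by $V$ and any one $s_\varphi$, and it is finitely presented.
\end{lmm}

\noindent \textbf{Proof.} A chart between proper clopen sets extends to an element of $V$, by means of a chart between their complements. So $V$ is transitive on $\I$. For the same reason it has two orbits on ordered pairs $(\varphi,\psi)$ with disjoint images, according to whether the images cover $\Can$. Fix $\varphi$, and represent these orbits by $(\varphi,v_1\varphi)$ and $(\varphi,v_2\varphi)$. The stabilizer of $\varphi$ is $V(\Can-U_\varphi)$, which is finitely generated. A finite presentation of $K$ is now obtained from one of $V$ by adding an involution $s$ that commutes with generators of this stabilizer, with $v_1sv_1^{-1}$, and with $v_2sv_2^{-1}$. \QED

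Theorem \ref{slow} is proved for this $K$ in Section \ref{slowsec}. Given that, everything else reduces to the following.

\begin{lmm}[Main lemma]\label{main} Let $r\geq2$ and $D>0$. There are a finitely presented group $G$, a normal subgroup $H$, and an isometric action of $G$ on a $\delta_1$-hyperbolic length space, such that
\begin{itemize}
\item[(a)] $H$ is a quotient of $K$;
\item[(b)] $G/H\cong(\Z/2\Z)^r$;
\item[(c)] every element of $G-H$ moves every point by at least $D$.
\end{itemize}
\end{lmm}

\noindent \textbf{Proof of Theorem \ref{mainthm}.} Apply the main lemma with $D=C(r)\delta_1$. A generating set of $G$ spans the vector space $G/H$, so it contains elements $g_1,\dots,g_r$ mapping to a basis. Any Nielsen equivalent tuple also maps to a basis, and thus has no entry in $H$. By (c) and Theorem \ref{kw}, the $g_i$ freely generate a free group.

Having finite index in $G$, the subgroup $H$ has exponential growth. The sets $A_n$ of Theorem \ref{slow} map to generating sets of $H$, and growth rates do not increase under quotients. Hence $h(H)=0$. \QED

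The proof of the main lemma occupies most of this section. We build a cube complex, choose relators whose axes in it are taut lines, and then pass to the quotient.

Let $P=K*F$, where $F$ is free on $t_1,\dots,t_r$. Consider the graph with vertex set $P/V$ which has an edge $e(p,x)$ joining $pV$ to $pxV$, for each $p\in P$ and each $x$ of the form $s_\varphi$ or $t_i^{\pm1}$. Edges with the same endpoints are identified, so that
\begin{equation}\label{frame}
e(pv,s_\varphi)=e(p,s_{v\varphi})\qquad\text{for } v\in V.
\end{equation}
Each coset $pK$ spans a copy of the Cayley graph of $W$. Collapsing these copies gives the Bass--Serre tree of $P$, viewed as a multiple HNN extension of $K$ over trivial groups. The Cayley graph of $W$ is the 1-skeleton of a CAT(0) cube complex, the Davis complex \cite{Da}. So our graph is the 1-skeleton of a CAT(0) cube complex $\Sigma$ on which $P$ acts, consisting of Davis complexes joined in a tree pattern by \emph{$t$-edges}.

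The hyperplane dual to a $t$-edge crosses nothing. Every other hyperplane lies in one Davis complex. There all of its dual edges carry the same generator of $W$, and crossing hyperplanes carry distinct commuting generators.

Next we single out four generators of $W$ with very large images. Choose disjoint cylinders $D_1,\dots,D_4$ that do not cover $\Can$. Also choose twelve disjoint cylinders $E_{ij}$, for $1\leq i\neq j\leq4$, that do not cover $\Can$. For each $j$, let $\varphi_j$ be a chart taking $E_{ij}$ onto $D_i$ for every $i\neq j$, and taking the rest of $\Can$ onto $\Can-\bigcup_iD_i$. Its image is $\Can-D_j$. Write $s_j=s_{\varphi_j}$.

\begin{lmm}[Rigid letters]\label{rigid} Let $i\neq j$.
\begin{itemize}
\item[(i)] For any $p\in P$, the hyperplanes dual to $e(p,s_i)$ and $e(p,s_j)$ do not cross, and no hyperplane crosses both.
\item[(ii)] If $v\in V$ satisfies $v\varphi_i=\varphi_k$ and $v\varphi_j=\varphi_l$, then $v=1$.
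\end{itemize}
\end{lmm}

\noindent \textbf{Proof.} The images of $\varphi_i$ and $\varphi_j$ intersect, and together they cover $\Can$. Thus $s_i$ and $s_j$ do not commute, and no $s_\psi$ commutes with both. This gives (i). In (ii) we have $k\neq l$ and $v(D_i)=D_k$, so
\[ E_{kl}=\varphi_l^{-1}(D_k)=\varphi_j^{-1}(v^{-1}D_k)=\varphi_j^{-1}(D_i)=E_{ij}. \]
Hence $(k,l)=(i,j)$, and $v$ is the identity on the images of $\varphi_i$ and $\varphi_j$. \QED

Now we choose the relators, depending on a large integer $M$. Let $B$ consist of $s_1$ and finitely many nontrivial generators of $V$, so that $B$ generates $K$. The relators are built from words $w$ in $s_1,\dots,s_4$, called \emph{blocks}. They are:
\begin{itemize}
\item[(I)] $t_i^{\epsilon}\,k\,t_i^{-\epsilon}\,w$, for each $i$, each $\epsilon=\pm1$ and each $k\in B$;
\item[(II)] the words $t_i^{2M}$ and $t_it_jt_i^{-1}t_j^{-1}$ (for $i<j$), with a block inserted after every letter.
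\end{itemize}
Every position in this list receives its own block. At most $c_0M$ blocks are needed, where $c_0$ does not depend on $M$.

To choose them, let $n$ be the least integer with $2^n\geq c_0M^2$. Thus $n=O(\log M)$, and we take $M$ large enough that $9n+15\leq M$. There is a binary word of length $2^n$ in which no subword of length $n$ occurs twice, namely a de Bruijn word. Substitute $s_1s_2s_3$ for $0$ and $s_1s_2s_4$ for $1$, and call the result $\Omega$. Then:
\begin{itemize}
\item[$(\dagger)$] A subword of $\Omega$ of length $3n+3$ occurs only once in $\Omega$, and its reverse does not occur.
\end{itemize}
Indeed, such a subword contains $n$ complete triples, which are located by the letters $s_1$; and it contains $s_1s_2$, whereas $\Omega$ does not contain $s_2s_1$. We take the blocks to be disjoint subwords of $\Omega$, each of length $M$.

A word $R=x_1\cdots x_q$ in the letters $s_j$, $t_i^{\pm1}$ and elements of $V$ determines a path in $\Sigma$. Extend the sequence $(x_a)$ periodically, and define $p_a\in P$ for $a\in\Z$ by $p_0=1$ and $p_a=p_{a-1}x_a$. Then $p_{a+q}=Rp_a$. The edges $e(p_{a-1},x_a)$ with $x_a\notin V$ form a bi-infinite path $\ell_R$, which $R$ translates.

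\begin{prp}[Short pieces]\label{pieces} For each relator $R$, the path $\ell_R$ is a taut line. If $R,R'$ are relators, $\gamma\in P$, and the lines $\ell_R$ and $\gamma\ell_{R'}$ share $9n+15$ consecutive edges, then $R=R'$ and $\gamma\in\grp{R}$.
\end{prp}

\noindent \textbf{Proof.} Take two consecutive edges of $\ell_R$. If both come from a block, Lemma \ref{rigid}(i) applies. Otherwise one is a $t$-edge, whose hyperplane crosses nothing, so we only need the two edges to be distinct. This is clear unless both are $t$-edges. That happens only at $t_i^\epsilon kt_i^{-\epsilon}$ with $1\neq k\in V$, and then they are distinct because $t_i^\epsilon kt_i^{-\epsilon}\notin V$.

Along each line, blocks of $M$ edges alternate with gaps of at most three edges. Since $9n+15\leq M$, the shared segment runs into at most one gap of each line. Removing those edges leaves at most three subsegments, with at least $9n+9$ edges in total. So some subsegment $\sigma$ with $3n+3$ edges lies inside a block on both lines.

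Write an interior vertex of $\sigma$ as $p_aV$ using $\ell_R$, and as $\gamma p'_bV$ using $\gamma\ell_{R'}$. Put $v=p_a^{-1}\gamma p'_b\in V$. The two edges of $\sigma$ at this vertex have the form
\[ e(p_a,s_k)=e(p_av,s_i)\qquad\text{and}\qquad e(p_a,s_l)=e(p_av,s_j), \]
where $s_k,s_l$ are their letters in $R$ and $s_i,s_j$ are their letters in $R'$. By \eqref{frame}, $v\varphi_i=\varphi_k$ and $v\varphi_j=\varphi_l$. So $v=1$ by Lemma \ref{rigid}(ii), and the two lines assign the same letter to each edge of $\sigma$.

By $(\dagger)$, both lines traverse $\sigma$ in the same direction, at the same position of $\Omega$. Each block is used once, so $R=R'$ and $a\equiv b$ modulo the length of $R$. Therefore $\gamma=p_ap_b^{-1}\in\grp{R}$. \QED

\noindent \textbf{Proof of Main Lemma.} \emph{The groups.} Let $N$ be the normal closure of the relators, let $\widehat G=P/N$, and let $H$ be the image of $K$ in $\widehat G$. By Lemma \ref{fp}, $\widehat G$ is finitely presented. The relators (I) make $H$ normal. After killing $H$, the relators (I) become trivial and the relators (II) lose their blocks, so
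\[ \widehat G/H\cong(\Z/2M\Z)^r. \]
Let $\theta:P\to(\Z/2M\Z)^r$ be the resulting map. Define $G<\widehat G$ to be the preimage of the subgroup of elements whose coordinates all lie in $\{0,M\}$. It has finite index, so it is finitely presented, and (a) and (b) hold.

\emph{The small cancellation condition.} By Theorem \ref{hagen}, $\Con$ is $\delta$-hyperbolic for some integer $\delta\geq1$. Note that $\Sigma$ and $\delta$ do not depend on $M$. By Lemma \ref{overlap}(i), the hyperplanes along $\ell_R$ form a geodesic $Y_R$ in $\Con$, which $R$ translates by at least $M$. Let $\Q$ consist of the pairs $(\gamma\grp{R}\gamma^{-1},\gamma Y_R)$, for all relators $R$ and all $\gamma\in P$. Then $T(\Q)\geq M$.

Suppose the $5\delta$-neighborhoods of two of these geodesics have two points in common at distance $L$. Then the first geodesic has two vertices at distance at least $L-10\delta-2$, each within $\kappa=10\delta+2$ of a vertex of the second. If $L\geq9n+30\delta+22$, then Lemma \ref{overlap}(ii) shows that the corresponding taut lines share at least $L-30\delta-7\geq9n+15$ consecutive edges. In that case the two members of $\Q$ coincide, by Proposition \ref{pieces}. Hence
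\[ \Delta(\Q)\leq 9n+30\delta+22=O(\log M). \]
The same argument shows that the stabilizer of $Y_R$ is $\grp{R}$. In particular, the stabilizer of each member of $\Q$ lies in $\ker\theta$.

\emph{Displacement in the contact graph.} Let $\gamma\in P$ map into $G-H$. Then some coordinate $\theta_i(\gamma)$ equals $M$. Regard $\Z/2M\Z$ as a cycle of length $2M$, and consider the function $f(pV)=\theta_i(p)$ on the vertices of $\Sigma$. It is constant on each Davis complex and changes by at most one along a $t$-edge, so it varies by at most one on any carrier.

For every vertex $x$, the points $f(x)$ and $f(\gamma x)$ are antipodal on the cycle. A path of length $q$ in $\Con$ from a hyperplane $J$ to $\gamma J$ gives a chain of $q+1$ carriers, consecutive ones intersecting, which joins some vertex $x$ to $\gamma x$. So $q+1\geq M$. It follows that $\gamma$ moves every point of the graph $\Con$ by at least $M-2$.

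\emph{The quotient.} Fix $\rho\geq D$ large enough for Theorem \ref{sc}, with its constants $\delta_0,\Delta_0,T_0$. Let $X$ be $\Con$ with the metric divided by $\sqrt M$. In this metric, as $M\to\infty$, the hyperbolicity constant and $\Delta(\Q)$ tend to zero, while $T(\Q)$ and the displacement bound $(M-2)/\sqrt M$ tend to infinity. Choose $M$ so large that Theorem \ref{sc} applies and $(M-2)/\sqrt M\geq\pi\sinh\rho$.

Then $\widehat G$ acts on the $\delta_1$-hyperbolic length space $\dot X_\rho/N$. Let $g\in G-H$. Every preimage $\gamma\in P$ of $g$ has $\theta(\gamma)\neq0$, and so fixes no member of $\Q$. By Lemma \ref{cone}, it moves every point of $\dot X_\rho$ by at least $\rho$. The distance by which $g$ moves a point of the quotient is the infimum of the distances by which its preimages move a lift of that point. This is at least $\rho\geq D$, proving (c). \QED

\noindent \textbf{Proof of Corollary \ref{qi}.} Take $r=2$ in Theorem \ref{mainthm}, and choose $H<L<G$ with both indices equal to two. All three groups are finitely presented and have exponential growth. If $h(L)=0$, use the pair $L<G$. Otherwise use $H<L$. \QED

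\noindent \textbf{Proof of Corollary \ref{rwalk}.} By Kesten \cite{Ke}, $\lambda(G,A)$ is the norm of $\frac1k\sum_{g\in A}g$ acting on $\ell^2(G)$. The set $A$ contains $g_1^{\pm1},g_2^{\pm1}$ for a free basis $g_1,g_2$ of a free subgroup. The sum of these four elements has norm $2\sqrt3$, again by \cite{Ke}, and each remaining term has norm one. This gives the first bound.

For a symmetric generating set $A$ of $H$, the probability $p^{(2n)}$ is the sum of the squares of the probabilities of all positions at time $n$. By Cauchy--Schwarz it is at least $1/b(H,A,n)$, so $\lambda(H,A)\geq e^{-h(H,A)/2}$. Apply this to the images of the sets $A_n$. \QED

\section{Slow generating sets}\label{slowsec}

It remains to prove Theorem \ref{slow}. Following \cite{SS}, we let Grigorchuk's group permute the pieces of a fine partition of $\Can$, and we place the other generators at two spots so far apart that short words cannot bring them together. This works for $K$ because its generators $s_\varphi$ are local, in the following sense. For a clopen set $U\neq\emptyset$, let $K(U)$ be the subgroup generated by $V(U)$ and the $s_\varphi$ with $U_\varphi\subset U$. Then $vK(U)v^{-1}=K(vU)$ for $v\in V$, and $K(U)$ commutes with $K(U')$ whenever $U$ and $U'$ are disjoint.

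Fix $m$ such that $V$ is generated by $m-1$ elements. For $n\geq1$ let
\[ Z=\{*\}\sqcup\big(L_n\times\{1,\dots,2m\}\big). \]
Partition $\Can$ into cylinders $C_z$ indexed by $z\in Z$. Permuting them by prefix replacement embeds $\Sym(Z)$ in $V$. Let $\Grig$ act on $Z$ through the coordinate $L_n$, fixing $*$. For $y\in L_n$ and $1\leq j\leq m$, put
\[ U_{y,j}=C_{(y,2j-1)}\cup C_{(y,2j)}. \]
The two spots are the words $\xi=1^n$ and $\eta=1^{n-1}0$ in $L_n$.

Choose generators $v_1,\dots,v_{m-1}$ of $V(U_{\eta,1})$. For $j<m$, let $u_j\in V(U_{\eta,j})$ be a conjugate of $v_j$ by an element of $\Sym(Z)$. Let $u_m=s_\varphi$ for a chart $\varphi$ with image $U_{\eta,m}$. Define $A_n\subset K$ to consist of
\begin{itemize}
\item the permutations of $Z$ given by $a,b,c,d$;
\item the transpositions of $*$ with $(\xi,i)$, for $1\leq i\leq2m$;
\item the elements $u_j^{\pm1}$, for $1\leq j\leq m$.
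\end{itemize}
This is a symmetric set with at most $4m+4$ elements.

\begin{prp}\label{count} Each $A_n$ generates $K$, and $h(K,A_n)\to0$ as $n\to\infty$.
\end{prp}

\noindent \textbf{Proof.} Since $\Grig$ is transitive on $L_n$, the group $\grp{A_n}$ contains the transposition of $*$ with every other point of $Z$. So it contains $\Sym(Z)$, hence $V(U_{\eta,1})$, and hence $V(C_z\cup C_{z'})$ for all $z,z'\in Z$.

Call an element of $V$ a \emph{swap} if it exchanges two disjoint cylinders by prefix replacement and fixes everything else. A conjugate of a swap is a product of swaps, so by simplicity the swaps generate $V$. Subdividing its cylinders, we may write any swap as a product of swaps each lying in some $V(C_z\cup C_{z'})$. Thus $\grp{A_n}$ contains $V$. It also contains $u_m$, so it equals $K$ by Lemma \ref{fp}.

Now fix $l\geq2$. The words of length at most $l$ in $a,b,c,d$ take $111\cdots$ to finitely many sequences, each with finitely many zeros. Let $n$ be so large that all these sequences have $n$-th digit $1$. If $g\in\Grig$ has length at most $l$, then $g(\xi)$ ends in $1$. Moreover $g(\eta)$ is obtained from $g(\xi)$ by changing this last digit to $0$, since $g$ is a bijection of $L_n$ preserving the relation of having the same first $n-1$ digits.

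For $g\in\Grig$, the conjugate $gu_jg^{-1}$ depends only on $j$ and $y=g(\eta)$. Indeed, if $g$ fixes $\eta$ then it fixes $U_{\eta,j}$ pointwise, and so commutes with $u_j$. Call this conjugate $u_{y,j}$. It lies in $K(U_{y,j})$, so the elements $u_{y,j}$ commute with one another.

Consider a word of length at most $l$ in $A_n$, and let $w$ be the word formed by its letters $a,b,c,d$. Let $O\subset L_n$ be the set of prefixes of length $n$ of the sequences in $O(w)$, and let $O'$ be the result of changing their last digits to $0$. Push the letters of $w$ to the right end of the word. This conjugates each of the other letters by a prefix of $w$. Each transposition becomes a transposition of the set $\{*\}\cup(O\times\{1,\dots,2m\})$, and each $u_j^{\pm1}$ becomes $u_{y,j}^{\pm1}$ for some $y\in O'$. As $O$ and $O'$ are disjoint, the elements of the first kind commute with those of the second. So the word represents
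\[ \sigma\cdot\prod_{y\in O',\ 1\leq j\leq m}u_{y,j}^{\,e_{y,j}}\cdot w, \]
where $\sigma$ is a permutation of $\{*\}\cup(O\times\{1,\dots,2m\})$ and $|e_{y,j}|\leq l$.

Theorem \ref{be} bounds the number of choices for the value of $w$ and for $O$, and also the size of $O$. We get
\[ b(K,A_n,l)\leq \exp(2Cl^\alpha)\cdot\lfloor1+2mCl^\alpha\rfloor!\cdot(2l+1)^{mCl^\alpha}\leq\exp(C'l^\alpha\log l), \]
with $C'$ independent of $l$ and $n$. Thus $h(K,A_n)\leq C'l^{\alpha-1}\log l$ for all large $n$. Since $l$ is arbitrary and $\alpha<1$, the proposition follows. \QED

\noindent \textbf{Proof of Theorem \ref{slow}.} After Lemma \ref{fp} and Proposition \ref{count}, we only need acylindrical hyperbolicity. The group $K$ is not virtually cyclic. By Osin's characterization \cite[Theorem 1.2]{Os}, it therefore suffices to find a loxodromic WPD element for its action on $\Con$.

Let $g=s_1s_2$. By Lemma \ref{rigid}(i), the path $\ell_g$ is a taut line, say with edges $e_j$ and hyperplanes $J_j$. So $g$ translates the geodesic $(J_j)$ by $2$. Fix an integer $\kappa\geq0$, and suppose $\gamma\in K$ moves both $J_0$ and $g^{\kappa+2}J_0=J_{2\kappa+4}$ by at most $\kappa$. By Lemma \ref{overlap}(ii), the line $\gamma\ell_g$ contains $e_{\kappa+1}$ and $e_{\kappa+2}$. Hence $\gamma^{-1}$ takes these edges to $e_j$ and $e_{j\pm1}$ for some $j$, and
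\[ |j|=d(J_0,\gamma^{-1}J_{\kappa+1})\leq2\kappa+1. \]
By Lemma \ref{rigid}(ii), only the identity fixes two consecutive edges of $\ell_g$. So there are finitely many such $\gamma$, which is the WPD condition. \QED

\begin{rmk} Our examples depend on torsion and on having few finite quotients. The group $H$ is generated by involutions. Also, a finite quotient of $K$ kills $V$ and so has order at most two; hence $G$ is not residually finite. We do not know whether uniform exponential growth passes to finite-index subgroups among torsion-free groups, or among residually finite groups. Nor do we settle the question that closes \cite{Ma}, namely whether subgroups of mapping class groups acting trivially on homology mod $3$ can have arbitrarily small positive growth rates as the surface varies.
\end{rmk}

\end{document}
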